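\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{remark}
\newtheorem{rema}[prop]{Remark}
\theoremstyle{definition}
\newtheorem*{exam}{Example}
\newtheorem{assu}[prop]{Assumption}
\numberwithin{equation}{section}

\def\cI{{\mathcal I}}
\def\cO{{\mathcal O}}
\def\cV{{\mathcal V}}
\def\cX{{\mathcal X}}
\def\A{{\mathbb A}}
\def\C{{\mathbb C}}
\def\PP{{\mathbb P}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\Pic{{\rm Pic}}
\def\Br{{\rm Br}}
\def\Pol{{\rm Pol}}

\begin{document}
\title[Rational points on smooth complete intersections]
{A Bertini theorem for rational points, and undecidability for smooth complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
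We deduce from the Bombieri--Lang conjecture that almost every sufficiently
positive complete intersection through a given smooth variety has no
rational points outside that variety. With the recent Diophantine definition
of $\Z$ in $\Q$, the method shows that solubility over $\Q$ is undecidable
for nonsingular systems of quadratic forms, and for smooth hypersurfaces
of any fixed degree $d>2n$ in $\PP^n$ when $n$ is large.
\end{abstract}
\maketitle

\section{Introduction}
\label{sec:introduction}

Let $X$ be a smooth projective variety over a number field $k$.
If $X$ has a rational point, then a search will find one.
To decide whether $X(k)$ is empty, we therefore need a certificate of
emptiness. The standard certificates come from the inclusions
$$X(k)\subset X(\A_k)^{\Br}\subset X(\A_k).$$
Kresch and Tschinkel \cite{kt} showed how to compute the obstruction given by
the algebraic part of the Brauer group, when $\Pic(X_{\bar k})$ is
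torsion free and explicitly given. This yields a decision procedure on
every class of such varieties for which that obstruction is the only one.

No procedure can work for all varieties over $\Q$, according to the negative
solution of Hilbert's tenth problem over $\Q$ announced in \cite{openai};
see also \cite{bb}.
A reduction due to Poonen \cite{poonen09} carries this over to
smooth projective varieties. It gives no control of their topology, and so
it says nothing about the most classical case, that of a nonsingular form or a
nonsingular system of forms.

A smooth complete intersection of dimension at least $3$ is simply connected,
has geometric Picard group $\Z$, and has only constant Brauer classes.
Sarnak and Wang \cite{sw} showed that conjectures of Lang nevertheless
force certain smooth hypersurfaces to violate the Hasse principle.
Poonen \cite{poonen01} obtained complete intersections
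with this property from the Bombieri--Lang conjecture.
Poonen and Voloch \cite{pv} conjectured that almost all hypersurfaces
of general type over $\Q$ have no rational point.

We show that, under the Bombieri--Lang conjecture, rational points on smooth
complete intersections are as complicated as on arbitrary smooth projective
varieties. The main result (Theorem \ref{bertini}) is of Bertini type.
Given a smooth subvariety $Y$ of a product of projective spaces,
almost every complete intersection $X\supset Y$ of large enough dimension and
canonical degree satisfies
$$X(k)=Y(k).$$
The conditions are explicit, and the exceptions are counted with a power saving.
It follows that every smooth projective variety has the same rational points
as a smooth hypersurface containing it, and as a smooth complete
intersection of quadrics containing it (Corollary \ref{embed}).
Hence, over any number field, a decision procedure for either class would
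give one for all varieties (Corollary \ref{reduction}).

Over $\Q$ we can fix the shape of the equations (Theorem \ref{undecidable}).
For large $n$, the problem is undecidable for smooth hypersurfaces in
$\PP^n$ of each degree $d>2n$.
For $4\le n$ and $d\le n$, Colliot-Th\'el\`ene's conjecture on rationally connected
varieties predicts the Hasse principle (see the appendix to \cite{pv}),
and hence decidability. So our bound should be within a factor of $2$
of the truth. We have nothing to say about the range $n<d\le 2n$.

These results are conditional on Assumption \ref{BL}.
A proof in Lean of a uniform version of the
Bombieri--Lang conjecture, by Alp\"oge et al., is reported in
\cite[Theorem 2.16]{enum}. We have not examined that proof, and we keep the
conjecture as a hypothesis. Theorem \ref{undecidable} also relies on the
preprint \cite{bb}.

The proof has three steps. First, twisted vector fields show that the
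subvarieties of the generic $X$ which do not lie in $Y$ are of general type
(Section \ref{sec:fields}). This is the method of Clemens, Ein, and Voisin
\cite{clemens}, \cite{ein}, \cite{voisin}, which we adapt to linear systems
with a base locus. Second, the correlation argument of Caporaso, Harris, and
Mazur \cite{chm} bounds the number of rational points of $X\smallsetminus Y$
for Zariski general $X$ (Section \ref{sec:uniformity}).
Third, we apply this bound to the total space of a polynomial
family of complete intersections, and average over translates of the family
(Section \ref{sec:counting}). This turns a bound on the number of extra points
into their absence. Decision problems are treated in
Section \ref{sec:eff}.

\section{Preliminaries}
\label{sec:prelim}

We fix a number field $k$, with ring of integers $\mathfrak o_k$.
A geometrically integral variety is \emph{of general type} if its
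smooth projective models have big canonical class.

\begin{assu}[Bombieri--Lang]
\label{BL}
If $T$ is a geometrically integral variety of general type and of positive
dimension over a number field $k'$, then $T(k')$ is not Zariski dense in $T$.
\end{assu}

The ambient space will be a product
$$P=\PP^{n_1}\times\dots\times\PP^{n_s}.$$
Degrees are elements of $\Z^s$. An inequality between degrees, strict or not,
is required to hold in every coordinate.
We write $S_a=H^0(P,\cO(a))$ for the space of forms of degree $a$.

A \emph{system} is a product $W=W_1\times\dots\times W_r$ of $k$-subspaces
$W_j\subset S_{d_j}$, viewed as an affine space.
A point $F=(F_1,\dots,F_r)$ of $W$ has a zero scheme $X_F\subset P$.
Put
\begin{equation}
\label{eq:mk}
m=\dim P-r,\qquad \kappa=d_1+\dots+d_r-(n_1+1,\dots,n_s+1).
\end{equation}
We always suppose $m\ge 1$.
We call $W$ \emph{smooth} if $X_F$ is smooth of pure dimension $m$ for
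general $F$; the canonical bundle of $X_F$ is then $\cO(\kappa)$.
A point of $W$ with values in a field is \emph{generic} if it lies over
the generic point of $W$.
A form $g$ of degree $a>0$ is \emph{admissible} for $W$ if
$$a\le d_j\quad\text{and}\quad g\,S_{d_j-a}\subset W_j\qquad\text{for all $j$}.$$

A closed subscheme $Y\subset P$ is \emph{cut out in degree $a$} if
$\cI_Y(a)$ is generated by global sections.
We allow $Y$ to be empty, or to have components of different dimensions.
Given $d_1,\dots,d_r$, set
$$W(Y)=\prod_{j=1}^r H^0(P,\cI_Y(d_j)).$$
If $0<a\le d_j$ for all $j$, then every form of degree $a$ vanishing on $Y$
is admissible for $W(Y)$.
The next fact is well known, cf.\ \cite{ka}.

\begin{lemm}
\label{smooth}
Suppose that $Y$ is smooth and cut out in degree $a$, with $0<a\le d_j$ for all
$j$. If $m\ge 2\dim Y$, then $W(Y)$ is smooth.
\end{lemm}

\begin{proof}
The pairs $(x,F)$ with $x\in X_F\smallsetminus Y$ form a vector bundle over
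$P\smallsetminus Y$. So the assertion away from $Y$ follows from generic
smoothness. Let $x$ lie on a component of $Y$ of dimension $y$.
The conormal space of $Y$ at $x$ has dimension $m+r-y$, and the linear map
$F\mapsto (dF_j(x))_j$ is onto the space of $r$-tuples of conormal vectors.
Linearly dependent tuples have codimension $m-y+1>y$.
Hence, for general $F$, the $dF_j$ are independent at every point of $Y$.
\end{proof}

We will force local solubility by means of a finite scheme $\Sigma$.
Choose totally positive generators $u$, $u'$ of distinct prime ideals of
$\mathfrak o_k$, with $u\equiv1 \bmod 8$ and $u'\equiv 1\bmod 8u$.
Both are squares at the places above $2$ and $\infty$.
Moreover $u'$ is a square at $u$, so $u$ is a square at $u'$ by Hilbert
reciprocity. At each remaining place, one of the units $u$, $u'$, $uu'$ is a square.
Let $\Sigma$ be the spectrum of the product of
$k(\sqrt u)$, $k(\sqrt{u'})$, $k(\sqrt{uu'})$, and a cubic field extension of $k$.
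Then $\Sigma(k)=\emptyset$, while any variety containing $\Sigma$ has points
over all completions of $k$ and has a zero-cycle of degree $1$.

\section{Beyond the Brauer--Manin obstruction}
\label{sec:results}

Let $X\subset\PP^n$ be a smooth complete intersection of dimension at least $3$.
By the Lefschetz theorems, $X_{\bar k}$ is simply connected and
$\Pic(X_{\bar k})$ is generated by the hyperplane class.
The map $\Br(k)\to\Br(X)$ is surjective \cite[Appendix A]{pv}. Consequently
\begin{equation}
\label{eq:noobs}
X(\A_k)^{\Br}=X(\A_k),
\end{equation}
and finite \'etale covers give no further obstruction.
We say that $X$ is \emph{unobstructed} if, in addition, $X(\A_k)\ne\emptyset$ and
$X$ has a zero-cycle of degree $1$.

For a system $W$, let $\Lambda\subset W(k)$ be the lattice of tuples of forms
with coefficients in $\mathfrak o_k$. Fix any norm on $\Lambda\otimes_\Z\R$, and let
$\Lambda(B)$ be the set of elements of $\Lambda$ of norm at most $B$.

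\begin{theo}
\label{bertini}
Grant Assumption \ref{BL}.
Let $Y\subset P$ be smooth and cut out in degree $a>0$, and let
$d_1,\dots,d_r\ge a$. With the notation \eqref{eq:mk}, suppose that
$$m>2\dim Y\qquad\text{and}\qquad \kappa>ma.$$
Then, for the system $W(Y)$, as $B\to\infty$,
$$\frac{\#\{F\in\Lambda(B)\,|\,X_F(k)\ne Y(k)\}}{\#\Lambda(B)}
=O\bigl(B^{-1/(m+3)}\bigr).$$
In particular, for almost all $F$ the scheme $X_F$ is smooth of dimension $m$
and $X_F(k)=Y(k)$.
\end{theo}

\begin{coro}
\label{embed}
Grant Assumption \ref{BL}. Let $Y$ be a smooth projective $k$-scheme, and let
$m\ge\max(3,2\dim Y+1)$. Then there is a closed embedding of $Y$ in an
unobstructed smooth hypersurface $X$ of dimension $m$ such that $X(k)=Y(k)$.
The same holds with a smooth complete intersection of quadrics in place of
a hypersurface.
\end{coro}

\begin{coro}
\label{reduction}
Grant Assumption \ref{BL}. Suppose that an algorithm decides the
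existence of a $k$-point on unobstructed smooth hypersurfaces, or on
unobstructed smooth complete intersections of quadrics.
Then an algorithm decides the existence of a $k$-point on arbitrary
$k$-varieties.
\end{coro}

\begin{theo}
\label{undecidable}
Grant Assumption \ref{BL}, and let $k=\Q$.
Let $D\subset\Z$ be recursively enumerable. Then there is an integer $n_0$
with the following property. Consider either
\begin{itemize}
\item[(i)] hypersurfaces of degree $d$ in $\PP^n$, where $n\ge n_0$ and $d>2n$, or
\item[(ii)] complete intersections of $r$ quadrics in $\PP^n$, where
$(3n+1)/4<r\le n-n_0$.
\end{itemize}
For each such $(n,d)$ or $(n,r)$ there is a family $(X_t)$ of that type,
with coefficients in $\Z[t]$, such that for all but finitely many $t\in\Q$
the variety $X_t$ is smooth and unobstructed, and
$$X_t(\Q)\ne\emptyset\quad\Longleftrightarrow\quad t\in D.$$
In particular, taking $D$ nonrecursive, we obtain an absolute constant $n_0$ such that
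the existence of a rational point is undecidable for unobstructed smooth varieties
of each single type in {\rm(i)} or {\rm(ii)}.
\end{theo}

\begin{rema}
Fix one of these types. Its members with a rational point form a recursively
enumerable set, so the members violating the Hasse principle do not.
Thus no obstruction that can be certified by a finite computation explains
all the violations. Likewise, no computable function of the coefficients bounds
the height of the smallest rational point.
\end{rema}

\begin{exam}
Let $Y$ be a line in $\PP^4$, and take $r=1$. Then $a=1$, $m=3$, and
$\kappa=d-5$. So for $d\ge9$, almost every threefold of degree $d$ containing
the line has no rational point off the line.
For $Y=\emptyset$ in $\PP^n$ the condition is $d>2n$, and the theorem gives
the prediction of \cite{pv} in this range.
\end{exam}

\begin{exam}
Let $Y\subset\PP^3\subset\PP^6$ be the Cassels--Guy surface
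$$5x^3+9y^3+10z^3+12t^3=0$$
over $\Q$. It has points everywhere locally, and the Brauer--Manin obstruction
to a rational point is computed in \cite{kt}.
For hypersurfaces we have $a=3$, $m=5$, and $\kappa=d-7$.
So for $d\ge23$, almost every fivefold of degree $d$ containing $Y$ is smooth and
violates the Hasse principle. By \eqref{eq:noobs}, its own Brauer group does not
detect this.
\end{exam}

\section{Twisted vector fields}
\label{sec:fields}

This section does not use Assumption \ref{BL}.
Let $W$ be a smooth system of dimension $N$, and let $W^\circ\subset W$ be a dense
open subset over which the $X_F$ are smooth of dimension $m$. The universal family
$$\cX=\{(x,F)\in P\times W^\circ\,|\,F_1(x)=\dots=F_r(x)=0\}$$
is smooth over $W^\circ$. It has dimension $N+m$ and canonical bundle $\cO(\kappa)$.

\begin{lemm}
\label{fields}
Let $g$ be an admissible form of degree $a$. Then $T_\cX\otimes\cO(a)$ is
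generated by global sections at every point $(x,F)$ with $g(x)\ne0$.
\end{lemm}

\begin{proof}
We write $x_{ui}$ for the coordinates of $x$ in the $u$th factor of $P$, and
$Z_{ui}$ for the corresponding variables in forms.
For $G\in S_d$ with $d\ge a$, consider the polar
$$\Pol_x(G)=\prod_{u=1}^s\frac{(d_u-a_u)!}{d_u!}
\Bigl(\sum_i x_{ui}\frac{\partial}{\partial Z_{ui}}\Bigr)^{a_u}G.$$
This is a form of degree $d-a$ in $Z$, whose coefficients are forms of
degree $a$ in $x$. Euler's identity gives
\begin{equation}
\label{eq:euler}
\Pol_x(G)(x)=G(x).
\end{equation}

The tangent bundle of $P\times W$ is $T_P\oplus\bigoplus_j W_j\otimes\cO$.
We write down three kinds of sections of its twist by $\cO(a)$.
The first two have a single nonzero component, in $W_j\otimes\cO(a)$. They are
\begin{gather}
\label{eq:v1}
h(x)\,(x_{ui}Z_{ui'}-x_{ui'}Z_{ui})\,gM
\qquad(h\in S_{a-\epsilon_u},\ M\in S_{d_j-a-\epsilon_u}),\\
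\label{eq:v2}
g(x)\,G-g\,\Pol_x(G)\qquad (G\in W_j),
\end{gather}
where $\epsilon_u$ is the $u$th basis vector of $\Z^s$.
For the third kind, let $\xi\in\bigoplus_u\mathfrak{gl}_{n_u+1}$.
It defines a vector field on $P$, and a derivation on forms. Take
\begin{equation}
\label{eq:v3}
\bigl(g(x)\,\xi;\ -g\,\Pol_x(\xi F_1),\ \dots,\ -g\,\Pol_x(\xi F_r)\bigr).
\end{equation}
The form $\xi F_j$ need not belong to $W_j$, but $g\,\Pol_x(\xi F_j)$ does, since
$g$ is admissible. For the same reason \eqref{eq:v1} and \eqref{eq:v2} take
values in $W_j$. The vector fields \eqref{eq:v1} visibly annihilate all the
equations $F_j(x)$, and the other two kinds do so by \eqref{eq:euler}.
So all of them restrict to sections of $T_\cX\otimes\cO(a)$.

Fix a geometric point $(x,F)$ of $\cX$ with $g(x)\ne0$.
The sections \eqref{eq:v3} project onto $T_xP$.
The kernel of $T_{(x,F)}\cX\to T_xP$ is the direct sum of the spaces
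$$\{G\in W_j\,|\,G(x)=0\}.$$
The ideal of $x$ is generated by linear forms on the factors of $P$.
Hence the values of \eqref{eq:v1} span the space of products $gH$ with
$H\in S_{d_j-a}$ and $H(x)=0$.
If $G\in W_j$ vanishes at $x$, then $g\,\Pol_x(G)$ is such a product, by
\eqref{eq:euler}. Adding it to \eqref{eq:v2} we obtain $g(x)G$.
Thus the kernel is spanned as well.
\end{proof}

\begin{prop}
\label{generaltype}
Let $W$ be a smooth system, and let $g$ be an admissible form of degree $a$, with
$\kappa>(m-1)a$. Let $F\in W(\Omega)$ be generic, where $\Omega$ is an
algebraically closed field. Then every integral subvariety $V\subset X_F$ of
positive dimension, on which $g$ is not identically zero, is of general type.
\end{prop}

\begin{proof}
Put $v=\dim V$, and let $\widetilde V\to V$ be a projective desingularization.
This morphism is defined over a finitely generated extension of $\bar k(F)$ in $\Omega$.
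By spreading out and generic smoothness, we obtain a smooth morphism
$B\to W^\circ_{\bar k}$, a smooth projective family $\cV\to B$, a morphism
$\cV\to\cX_{\bar k}$ over $W^\circ_{\bar k}$, and a point $b\in B(\Omega)$ above $F$
at which the fiber is $\widetilde V\to X_F$.

Extend scalars to $\Omega$, and replace $B$ by a locally closed subvariety
through $b$ which is \'etale over $W^\circ_\Omega$.
Now $\cV$ is smooth of dimension $N+v$.
Let $f\colon\cV\to\cX_\Omega$ be the resulting morphism.
At a general point $p\in\widetilde V$, the differential of $f$ is injective
and $g(f(p))\ne0$.

By Lemma \ref{fields}, the bundle
$$\textstyle\bigwedge^{N+v}T^*_\cX\otimes\cO\bigl((m-v)a-\kappa\bigr)
\ \cong\ \bigwedge^{m-v}\bigl(T_\cX\otimes\cO(a)\bigr)$$
is generated by global sections at $f(p)$.
So one of its sections pulls back to a section of
$\omega_\cV\otimes f^*\cO((m-v)a-\kappa)$ which is nonzero at $p$.
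Since $\omega_\cV|_{\widetilde V}\cong\omega_{\widetilde V}$, the canonical class of
$\widetilde V$ is the sum of an effective class and the pullback of
$\cO(\kappa-(m-v)a)$.
This last bundle is ample on $P$, because $v\ge1$. Its pullback to
$\widetilde V$ is therefore big.
\end{proof}

\section{Uniformity}
\label{sec:uniformity}

We use the fibered power theorem of Abramovich \cite{abramovich}.
It states that if $\cV\to B$ is a smooth projective family of
complex varieties of general type and of positive dimension, with $B$ irreducible,
then some fibered power $\cV^M_B$ has a dominant rational map to a variety of
general type and of positive dimension.
When the family is defined over a number field, spreading out and specializing
gives such a map over a finite extension of that field.

The following is a form of the uniformity theorems of \cite{chm} and
\cite{av}. We include a proof, because our hypothesis concerns only the
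generic member.

\begin{prop}
\label{uniform}
Grant Assumption \ref{BL}. Let $W$ be a system and $Y\subset P$ a closed subscheme.
Suppose that, for every generic $F$ with values in an algebraically closed field,
every integral subvariety of $X_F$ of positive dimension not contained in $Y$
is of general type. Then there are a dense open subset $U\subset W$ and a constant
$C$ such that
$$\#\bigl(X_F(k)\smallsetminus Y(k)\bigr)\le C\qquad\text{for all $F\in U(k)$}.$$
\end{prop}

\begin{proof}
Suppose not. Enumerate the proper closed subsets $E_1,E_2,\dots$ of $W$.
For each $i$ there is a point $F^{(i)}\in W(k)$ outside $E_1\cup\dots\cup E_i$ such
that $X_{F^{(i)}}\smallsetminus Y$ has at least $i$ rational points.
Let $K$ be the ultrapower of $k$ by a nonprincipal ultrafilter on the positive
integers. The sequence $(F^{(i)})$ defines a generic point $F\in W(K)$ for which
$X_F(K)\smallsetminus Y(K)$ is infinite.

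Let $V$ be a component of positive dimension of the Zariski closure of this set.
Then $V(K)$ is dense in $V$, so $V$ is geometrically integral.
It is not contained in $Y$, so it is of general type.
Write $V=V_0\otimes_{K_0}K$, where $K_0\subset K$ is finitely generated over $k$.
As $k$ is algebraically closed in $K$, we have $K_0=k(B)$ for a geometrically
integral $k$-variety $B$. After shrinking $B$, a smooth projective model of $V_0$
extends to a smooth projective family $\cV\to B$ of varieties of general type.

Fix $M\ge1$. The $K_0$-variety $V_0^M$ has only countably many proper closed subsets.
Since $V(K)$ is dense, any finite number of them are avoided by some $K$-point.
The field $K$ is $\aleph_1$-saturated, so a single $K$-point avoids them all.
This gives a $K$-point of the $k$-variety $\cV^M_B$ lying over its generic point.
By {\L}o\'s's theorem, no proper closed subset of $\cV^M_B$ contains all of its
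$k$-points.

Now choose $M$ as in the fibered power theorem. Over some number field,
$\cV^M_B$ dominates a variety of general type and of positive dimension.
The rational points of that variety are then dense, contrary to Assumption \ref{BL}.
\end{proof}

\begin{coro}
\label{finite}
Grant Assumption \ref{BL}. Let $Y\subset P$ be smooth and cut out in degree $a$,
with $0<a\le d_j$ for all $j$. If $m\ge2\dim Y$ and $\kappa>(m-1)a$, then the
conclusion of Proposition \ref{uniform} holds for $W(Y)$.
\end{coro}

\begin{proof}
The system is smooth by Lemma \ref{smooth}. If $V\not\subset Y$, then some
$g\in H^0(P,\cI_Y(a))$ is not identically zero on $V$, and
Proposition \ref{generaltype} applies.
\end{proof}

\section{Removing the extra points}
\label{sec:counting}

\begin{proof}[Proof of Theorem \ref{bertini}]
Write $W=W(Y)$, and call $F\in W(k)$ \emph{bad} if $X_F(k)\ne Y(k)$.
Put $e=m+3$, and consider
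$$P'=P\times\PP^1,\qquad Y'=Y\times\PP^1,\qquad a'=(a,1),\qquad d'_j=(d_j,e).$$
The scheme $Y'$ is smooth and cut out in degree $a'$.
The invariants \eqref{eq:mk} of $W(Y')$ are $m'=m+1$ and $\kappa'=(\kappa,re-2)$.
Our hypotheses give
$$m'\ge2\dim Y',\qquad \kappa'>(ma,m)=(m'-1)a'.$$
So Corollary \ref{finite} provides a dense open subset $U'\subset W(Y')$ and a
constant $C$.

Let $t$ be an affine coordinate on $\PP^1$. We identify $W(Y')$ with $W^{e+1}$, by
writing its elements as
$$F+tG_1+\dots+t^eG_e,\qquad F,G_1,\dots,G_e\in W.$$
Fix $G_1,\dots,G_e\in\Lambda$ such that the open set
$$U=\{F\in W\,|\,(F,G_1,\dots,G_e)\in U'\}$$
is nonempty, and put $G(t)=tG_1+\dots+t^eG_e$.
Each $\tau\in k$ for which $F+G(\tau)$ is bad gives a rational point of the zero
scheme of $F+G(t)$ in $P'$, lying over $\tau$ and outside $Y'$. Hence
\begin{equation}
\label{eq:few}
\#\{\tau\in k\,|\,F+G(\tau)\text{ is bad}\}\le C\qquad\text{for all $F\in U(k)$}.
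\end{equation}

Let $\rho$ be the rank of $\Lambda$, let $\beta(B)$ be the number of bad elements of
$\Lambda(B)$, and put $T=\lfloor B^{1/e}\rfloor$.
There is a constant $c$ with the following property: if $F^*\in\Lambda(B)$ and
$\tau\in\{1,\dots,T\}$, then
$$F:=F^*-G(\tau)\in\Lambda(cB).$$
We count the pairs $(F^*,\tau)$ with $F^*$ bad according to the value of $F$.
By \eqref{eq:few}, each $F\in U(k)$ arises from at most $C$ pairs.
Any other $F$ arises from at most $T$ pairs. There are $O(B^{\rho-1})$ elements of
$\Lambda(cB)$ outside $U$, since they are zeros of a nonzero polynomial on
$\Lambda\otimes\R$. Therefore
$$T\,\beta(B)\le C\,\#\Lambda(cB)+O(TB^{\rho-1}).$$
As $\#\Lambda(B)$ has order of magnitude $B^\rho$, we conclude that
$\beta(B)/\#\Lambda(B)=O(B^{-1/e})$.
The last assertion of the theorem follows from Lemma \ref{smooth}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{embed}]
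Replace $Y$ by its disjoint union with the scheme $\Sigma$ of
Section \ref{sec:prelim}. This does not change $Y(k)$, and now every smooth complete
intersection of dimension $m$ containing $Y$ is unobstructed.

For the first assertion, embed $Y$ in $\PP^{m+1}$ by a general projection, and
apply Theorem \ref{bertini} with $r=1$ and $d_1$ large.

For the second, a Veronese embedding of high degree realizes $Y$ as a subscheme
of $\PP^n$ cut out in degree $2$ \cite{mumford}. This property persists under linear
embeddings of $\PP^n$, so we may take $n>4m+1$.
Apply Theorem \ref{bertini} with $r=n-m$ and $a=d_1=\dots=d_r=2$.
Here $\kappa=n-2m-1>2m$, as required.
\end{proof}

\section{Effectivity}
\label{sec:eff}

We use two results of Poonen \cite{poonen09}, valid over any number field $k$.
\begin{itemize}
\item[(P1)] If the existence of a $k$-point is decidable for smooth projective
geometrically integral $k$-varieties, then it is decidable for all $k$-varieties.
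\item[(P2)] If $U$ is an open subvariety of a projective $k$-variety $Z$, then
there are a smooth projective $k$-scheme $Y$ and a morphism $Y\to Z$ which maps
$Y(k)$ onto $U(k)$.
\end{itemize}
The open set and the constant in Proposition \ref{uniform} are ineffective.
Neither proof below needs to know them.

\begin{proof}[Proof of Corollary \ref{reduction}]
By (P1), it suffices to treat a smooth projective variety $Y$.
Run two searches in parallel. The first looks for a point of $Y(k)$.
The second enumerates the closed embeddings of $Y\sqcup\Sigma$ in smooth complete
intersections $X$ of the given kind and of dimension at least $3$.
Such an enumeration exists, since being a closed embedding and being smooth can be tested
by Gr\"obner basis computations. Each $X$ is unobstructed. We apply the
given algorithm to it, and stop if $X(k)=\emptyset$.

The first search stops exactly when $Y(k)\ne\emptyset$.
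By Corollary \ref{embed}, applied to $Y\sqcup\Sigma$, the second stops exactly when
$Y(k)=\emptyset$.
\end{proof}

For Theorem \ref{undecidable} we also need the theorem of \cite{bb} that $\Z$ is
Diophantine in $\Q$: there is a polynomial $f(t,z_1,\dots,z_q)$ over $\Z$ such that
a rational number $t$ is an integer if and only if $f(t,z)=0$ for some $z\in\Q^q$.
Combined with the theorem of Davis, Putnam, Robinson, and Matiyasevich
\cite{matiyasevich}, it shows that every recursively enumerable subset of $\Z$ is
the image of $U(\Q)$ under a morphism $U\to\A^1$ of affine $\Q$-varieties.

\begin{proof}[Proof of Theorem \ref{undecidable}]
\emph{Step 1. A projective family.}
Choose $U\to\A^1$ such that $U(\Q)$ has image $D$.
Compactify $U$ so that this morphism extends to a morphism to $\PP^1$.
Apply (P2), and add $\Sigma\times\PP^1$ as a disjoint piece.
We obtain a smooth projective scheme $Y$ and a morphism $\pi\colon Y\to\PP^1$
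such that $\pi(Y(\Q))=D$, and such that every fiber $Y_t$, $t\in\Q$, contains $\Sigma$.

\medskip
\noindent
\emph{Step 2. An embedding.}
Let $L$ be a high power of a very ample line bundle on $Y$.
Then the complete linear system embeds $Y$ in $\PP^{q}$, with $q\ge 2\dim Y$,
as a subscheme cut out in degree $2$. Moreover $L\otimes\pi^*\cO(-1)$ is
generated by global sections.
The graph of $\pi$ in $Y\times\PP^1$ is the zero scheme of a section of
$\pi^*\cO(1)\boxtimes\cO(1)$. Multiply this section by the sections of
$L\otimes\pi^*\cO(-1)$. The products still define the graph, and they are
restrictions of forms of degree $(1,1)$.

We identify $Y$ with this graph. For every $n\ge q$, the subscheme
$$Y\subset\PP^{q}\times\PP^1\subset\PP^n\times\PP^1$$
is then cut out in degree $(2,1)$. Set $n_0=2q$. Note that $n_0\ge4$.

\medskip
\noindent
\emph{Step 3. Finiteness.}
Put $e=n+2$. Let $W=W(Y)$ be the system on $\PP^n\times\PP^1$ consisting of one form
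of degree $(d,e)$ in case (i), and of $r$ forms of degree $(2,e)$ in case (ii).
In both cases $m\ge n_0$, so $W$ is smooth by Lemma \ref{smooth}.
We claim that the conclusion of Proposition \ref{uniform} holds.

In case (ii) we have $m-1=n-r$ and
$$\kappa=(2r-n-1,\,re-2)>(n-r)\cdot(2,1),$$
because $4r>3n+1$. So Corollary \ref{finite} applies.

In case (i), let $F$ be generic, and let $V\subset X_F$ be an integral subvariety of
positive dimension not contained in $Y$.
Suppose first that $V\not\subset\PP^{q}\times\PP^1$.
Then some form of degree $(1,1)$ vanishes on $\PP^{q}\times\PP^1$ but not on $V$.
This form is admissible, and
$$\kappa=(d-n-1,\,e-2)>(n-1)\cdot(1,1).$$
Hence $V$ is of general type, by Proposition \ref{generaltype}.

Suppose next that $V\subset\PP^{q}\times\PP^1$.
Restriction maps $W$ onto the system of forms of degree $(d,e)$ on
$\PP^{q}\times\PP^1$ vanishing on $Y$. That system is smooth by Lemma \ref{smooth},
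and the restriction of $F$ is generic in it. Since $d>2n\ge4q$, we have
$$(d-q-1,\,e-2)>(q-1)\cdot(2,1).$$
Apply Proposition \ref{generaltype} on $\PP^{q}\times\PP^1$, with a form of degree
$(2,1)$ that vanishes on $Y$ but not on $V$. Again $V$ is of general type.
The claim now follows from Proposition \ref{uniform}.

\medskip
\noindent
\emph{Step 4. The fibers.}
By Step 3, there is $F\in W(\Q)$ with integer coefficients such that $X=X_F$ is
smooth of dimension $m$ and $X(\Q)\smallsetminus Y(\Q)$ is finite.
For all but finitely many $t\in\Q$, the fiber $X_t\subset\PP^n$ is a smooth
complete intersection of the prescribed type, and $X_t(\Q)=Y_t(\Q)$.
This fiber has dimension at least $3$ and contains $\Sigma$, so it is unobstructed.
Finally, $Y_t(\Q)$ is nonempty exactly when $t\in D$.

An algorithm for varieties of this type would decide membership in $D$ outside
a finite set, and $D$ would be recursive.
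\end{proof}

\begin{thebibliography}{99}

\bibitem{abramovich} D. Abramovich,
\emph{A high fibered power of a family of varieties of general type dominates a
variety of general type}, Invent. Math. \textbf{128} (1997), 481--494.

\bibitem{av} D. Abramovich and J. F. Voloch,
\emph{Lang's conjectures, fibered powers, and uniformity},
New York J. Math. \textbf{2} (1996), 20--34.

\bibitem{bb} M. Bhargava and A. Burungale,
\emph{A Diophantine definition of $\Z$ in $\Q$}, arXiv:2611.16130.

\bibitem{chm} L. Caporaso, J. Harris, and B. Mazur,
\emph{Uniformity of rational points}, J. Amer. Math. Soc. \textbf{10} (1997), 1--35.

\bibitem{clemens} H. Clemens,
\emph{Curves on generic hypersurfaces},
Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{19} (1986), 629--636.

\bibitem{ein} L. Ein,
\emph{Subvarieties of generic complete intersections},
Invent. Math. \textbf{94} (1988), 163--169.

\bibitem{enum}
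\emph{Enumerative Galois theory via uniform Bombieri--Lang}, preprint,
arXiv:2612.46628.

\bibitem{ka} S. L. Kleiman and A. B. Altman,
\emph{Bertini theorems for hypersurface sections containing a subscheme},
Comm. Algebra \textbf{7} (1979), 775--790.

\bibitem{kt} A. Kresch and Yu. Tschinkel,
\emph{Effectivity of Brauer--Manin obstructions},
Adv. Math. \textbf{218} (2008), 1--27.

\bibitem{matiyasevich} Yu. V. Matiyasevich,
\emph{Hilbert's tenth problem}, MIT Press, Cambridge, MA, 1993.

\bibitem{mumford} D. Mumford,
\emph{Varieties defined by quadratic equations}, in: Questions on algebraic
varieties (C.I.M.E., Varenna, 1969), Cremonese, Rome, 1970, 29--100.

\bibitem{openai} OpenAI,
\emph{Hilbert's tenth problem over the rational numbers}, preprint, 2026,
\texttt{github.com/openai/math}.

\bibitem{poonen01} B. Poonen,
\emph{The Hasse principle for complete intersections in projective space}, in:
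Rational points on algebraic varieties, Progr. Math. \textbf{199},
Birkh\"auser, Basel, 2001, 307--311.

\bibitem{poonen09} B. Poonen,
\emph{Existence of rational points on smooth projective varieties},
J. Eur. Math. Soc. \textbf{11} (2009), 529--543.

\bibitem{pv} B. Poonen and J. F. Voloch,
\emph{Random Diophantine equations}, with appendices by J.-L. Colliot-Th\'el\`ene
and N. M. Katz, in: Arithmetic of higher-dimensional algebraic varieties,
Progr. Math. \textbf{226}, Birkh\"auser, Boston, 2004, 175--184.

\bibitem{sw} P. Sarnak and L. Wang,
\emph{Some hypersurfaces in $\PP^4$ and the Hasse principle},
C. R. Acad. Sci. Paris S\'er. I Math. \textbf{321} (1995), 319--322.

\bibitem{voisin} C. Voisin,
\emph{On a conjecture of Clemens on rational curves on hypersurfaces},
J. Differential Geom. \textbf{44} (1996), 200--213.

\end{thebibliography}

\end{document}
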